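\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Clns}{Cl^{ns}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\Yg}{Y_{\overline\eta}}
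\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[The integral Noether--Lefschetz theorem]{The integral Noether--Lefschetz theorem for normal threefolds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^N_k$ be a normal threefold over an algebraically closed field $k\neq\Fbar$, and let $Y\in|\cO_X(d)|$ be very general. For $d\geq2$ we prove that $\Cl(X)\to\Cl(Y)$ is an isomorphism, with exactly these exceptions: cubics in $\PP^3$, and quadric sections of scrolls, of quadrics, and of the Veronese cone. For $d=1$ the map fails to be an isomorphism exactly when the monodromy group is finite and nontrivial. Over $\Fbar$ the isomorphism for $d\geq2$ holds for a dense set of $Y$ under a parity condition, which the Tate conjecture predicts to be necessary.
\end{abstract}

\maketitle

\section{Introduction}

The Noether--Lefschetz theorem says that every divisor class on a very general complex surface of degree $d\geq4$ in $\PP^3$ comes from $\PP^3$. For quadrics and cubics this is false. Ji \cite{Ji} proved a version for an arbitrary normal projective threefold $X$, with a very ample line bundle $\cL_0$, over any algebraically closed field $k\neq\Fbar$. She showed that $\Cl(X)\to\Cl(Y)$ is injective with torsion cokernel for very general $Y\in|\cL_0^{\otimes d}|$ when $d=4$ or $d\geq6$. Here we remove the torsion, and we determine for each $(X,\cL_0)$ exactly which degrees $d\geq2$ are allowed.

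Call $(X,\cL_0)$ a \emph{scroll} if there are a rank $3$ vector bundle $\mathcal E$ on a smooth projective curve and a birational morphism $\mu\colon\PP(\mathcal E)\to X$ with $\mu^*\cL_0=\cO(1)$. This includes $(\PP^3,\cO(1))$ and the singular quadrics. Call $(X,\cL_0,d)$ \emph{exceptional} if either
\begin{itemize}
\item $d=3$ and $(X,\cL_0)=(\PP^3,\cO(1))$, or
\item $d=2$ and $(X,\cL_0)$ is a scroll, the smooth quadric in $\PP^4$, or the cone in $\PP^6$ over the Veronese surface.
\end{itemize}
For general $Y$ put $r=\dim\IH^2(Y)-\dim\IH^2(X)$, where $\IH$ is $\ell$-adic intersection cohomology. This number is independent of $\ell\neq\chara k$ \cite{Fuj}, and it equals $b_2(Y)-b_2(X)$ if $X$ is smooth.

\begin{thm}[Theorems~\ref{thm:inj}, \ref{thm:surj} and~\ref{thm:Fp}]\label{thm:main}
Let $X$ be a normal projective threefold over an algebraically closed field $k$, let $\cL_0$ be very ample on $X$, and let $d\geq1$. For $Y\in|\cL_0^{\otimes d}|$, the map
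\[\Cl(X)\longrightarrow\Cl(Y)\]
\begin{enumerate}
\item\label{m1} is injective, with finitely generated free cokernel, for general $Y$;
\item\label{m2} is an isomorphism for very general $Y$, if $d\geq2$, the triple $(X,\cL_0,d)$ is not exceptional, and $k\neq\Fbar$;
\item\label{m3} is an isomorphism for a Zariski dense set of $Y$, if $d\geq2$, the triple is not exceptional, $k=\Fbar$, and $r$ is even;
\item\label{m4} is not surjective for general $Y$, if the triple is exceptional.
\end{enumerate}
\end{thm}

Thus \eqref{m2} applies to every $X$ when $d\geq4$, and to every $X\neq\PP^3$ when $d=3$. A property holds for \emph{very general} $Y$ if it holds outside a countable union of proper closed subsets and the remaining $k$-points are Zariski dense. The last condition is part of the assertion when $k$ is countable. The parity condition in \eqref{m3} is necessary if the Tate conjecture holds for surfaces (Remark~\ref{rem:parity}).

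For $d=1$ we give a necessary and sufficient condition of another kind. Let $G$ be the monodromy group of $\IH^2(Y)$ as $Y$ moves in its linear system (\S\ref{sec:radon}).

\begin{thm}[Theorem~\ref{thm:surj} and Corollary~\ref{cor:vg}]\label{thm:d=1}
Let $X$ be a normal projective threefold over an algebraically closed field $k\neq\Fbar$, and let $\cL$ be very ample. For very general $Y\in|\cL|$, the cokernel of $\Cl(X)\hookrightarrow\Cl(Y)$ is zero if $G$ is infinite, and is $\mathbb Z^r$ if $G$ is finite.
\end{thm}

\begin{cor}\label{cor:adjoint}
For each $\delta$ there is a number $p_0(\delta)$ with the following property. In Theorem~\ref{thm:d=1}, suppose that $\cL^3\leq\delta$ and that $\chara k$ is $0$ or exceeds $p_0(\delta)$. Let $\mu\colon\tilde X\to X$ be a resolution. Then the cokernel is zero if $H^0(\tilde X,\omega_{\tilde X}\otimes\mu^*\cL)\neq0$, and is $\mathbb Z^r$ otherwise.
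\end{cor}

In each positive characteristic there is a smooth threefold with very ample canonical bundle for which surjectivity fails when $d=1$ (Remark~\ref{rem:fermat}). So $p_0$ must depend on $\delta$. We do not obtain a list of the pairs $(X,\cL)$ with finite $G$ in small characteristic.

\subsection{Comparison with earlier results}
\begin{enumerate}
\item In characteristic $0$, Theorem~\ref{thm:main}\eqref{m1} is due to Ravindra and Srinivas \cite[Theorem 1 and \S5]{RS06}, who also discuss the generic section in any characteristic. In characteristic $p$, injectivity is due to Weil \cite{Weil} for very general $Y$, and to Ji \cite{Ji} for general $Y$ and $d\geq2$. The main addition here is that the cokernel has no torsion, including $p$-torsion.

\item For smooth complex threefolds, Moishezon \cite{Moi} gave a criterion for surjectivity in terms of Hodge numbers, and the cases of finite monodromy are classified; see \cite[\S2]{Fed}. For normal threefolds in characteristic $0$, Ravindra and Srinivas \cite{RS09} proved surjectivity when the adjoint sheaf is globally generated. They allow ample basepoint-free systems, which we do not treat. For very ample systems, Corollary~\ref{cor:adjoint} needs only one section. Monodromy arguments for complex varieties with isolated singularities appear in \cite{DF,Klo}.

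\item In characteristic $p$, Deligne treated complete intersections in projective space \cite{SGA7}. For arbitrary normal threefolds, the best previous result known to us is Ji's. Theorem~\ref{thm:main}\eqref{m2} makes it integral and adds $d=2,3,5$, and \eqref{m4} shows that the list of exceptions is exact. Ji's theorem also has a part in dimension at least $4$, which is not our subject.

\item Over finite fields, de Jong and Katz \cite{dJK} used large monodromy to bound Picard numbers in families of smooth surfaces; see also \cite[\S4]{Mor}. Part \eqref{m3} follows their strategy.
\end{enumerate}

\subsection{Outline}
For injectivity we fiber $X$ by curves, as N\'eron and Ji do. Torsion in the cokernel is excluded because the function field of $\PP^2$ is algebraically closed in that of its geometric generic line.

For surjectivity we return to the monodromy argument of Lefschetz and Deligne. Brylinski's Radon transform replaces Lefschetz pencils, so that singularities and wild ramification cause no difficulty. A class that does not come from $X$ forces $G$ to be finite. Following Griffiths--Harris \cite{GH} and Ji, we then degenerate $Y$ to a union $S_1\cup S_2$. We only need to follow cohomology through the degeneration. If the genus of $S_1\cap S_2$ exceeds the irregularity of $X$, classes of weight $1$ appear and $G$ is infinite. The triples for which the two numbers are equal are the exceptional ones.

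Conversely, when $G$ is finite we must construct divisors. We do this by a variant of Poincar\'e's method of normal functions, which reduces the problem to the Tate conjecture for a product of two curves.

Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:inj} treats injectivity and torsion, and Section~\ref{sec:surj} treats surjectivity.

\section{Preliminaries}\label{sec:prelim}

We fix notation in \S\ref{sec:notation}, compare generic and closed fibers in \S\ref{sec:sp}, recall the Radon transform in \S\ref{sec:radon}, and classify the threefolds of smallest sectional genus in \S\ref{sec:genus}.

\subsection{Class groups and cohomology}\label{sec:notation}

Let $Z$ be a normal projective variety over an algebraically closed field. We use the following standard facts; see \cite[\S2.1]{Ji}. The algebraically trivial classes $\Cl^0(Z)$ are the points of an abelian variety $\mathbf{Cl}^0(Z)$, dual to the Albanese variety $\Alb(Z)$ for rational maps. We write $q(Z)$ for its dimension. The group $\Clns(Z)=\Cl(Z)/\Cl^0(Z)$ is finitely generated, and it is unchanged by extension of the algebraically closed ground field. If $\tilde Z$ is a resolution, then $\Cl^0(Z)=\Pic^0(\tilde Z)$, and $\Clns(Z)$ is the quotient of $\NS(\tilde Z)$ by the exceptional divisors.

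\'Etale cohomology has coefficients in $\Ql$, with $\ell\neq\chara k$. Kummer theory gives $\dim H^1(Z^{\reg})=2q(Z)$. If $Z$ is a surface, $\IH^2(Z)$ is the orthogonal complement of the exceptional curves in $H^2(\tilde Z)$. It injects into $H^2(Z^{\reg})$, and $\Clns(Z)\otimes\Ql$ injects into $\IH^2(Z)(1)$. Weights of Galois representations of finitely generated fields are defined by spreading out over $\mathbb Z$, as in \cite{WeilII}. We write $\Gal$ for the automorphism group of a normal algebraic extension, separable or not.

\begin{assumption}\label{ass}
Throughout, $X$ is a normal projective threefold over an algebraically closed field $k$, embedded in $\PP^N$ by the complete linear system $P=|\cL|$ of a very ample line bundle. We write $\pi\colon\mathcal Y\to P$ for the universal member, $K=k(P)$, and $\Yg$ for the geometric generic member, a surface over $\overline K$.
\end{assumption}

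The projection $\mathrm{pr}\colon\mathcal Y\to X$ is a projective bundle. By Bertini's theorems, a general $Y\in P$ is a normal surface with $Y^{\reg}=Y\cap X^{\reg}$. Restriction of divisor classes means the map $\Pic(X^{\reg})\to\Pic(Y^{\reg})$.

\subsection{Specialization of N\'eron--Severi groups}\label{sec:sp}

Let $f\colon\cS\to B$ be a smooth projective family of connected surfaces over a $k$-variety. The specialization maps $\NS(\cS_{\overline\eta})\to\NS(S_b)$ preserve intersection numbers. The points where the rank $\rho$ jumps form a countable union of proper closed subsets \cite[\S3]{MP}. The cokernel of specialization can have $p$-torsion at special points, but not at general ones.

\begin{lem}\label{lem:sp}
After replacing $B$ by a variety generically finite and dominant over it, $\NS(\cS_{\overline\eta})\to\NS(S_b)$ is injective with torsion-free cokernel for every $b\in B(k)$.
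\end{lem}

\begin{proof}
We may assume that every element of $\Lambda=\NS(\cS_{\overline\eta})$ comes from a line bundle on $\cS$. For $\nu\in\Lambda_{\mathbb Q}$, let $\mathbf P^\nu\subset\mathbf{Pic}_{\cS/B}$ be the open and closed subscheme of classes $\xi$ with $\xi^2=\nu^2$ and $\xi\cdot\lambda=\nu\cdot\lambda$ for all $\lambda\in\Lambda$. These classes have a fixed Hilbert polynomial, so $\mathbf P^\nu$ is of finite type over $B$ \cite[Theorem 9.6.20]{Kle}.

By the Hodge index theorem, $\mathbf P^0=\mathbf{Pic}^\tau_{\cS/B}$. The connected components of its geometric generic fiber are indexed by $\Lambda_{\rm tors}$, and each contains a section. After shrinking $B$, these sections meet each component of every fiber exactly once. Then specialization is bijective on torsion. It is therefore injective, since its kernel is numerically trivial.

Let $\Lambda^\vee\subset\Lambda_{\mathbb Q}$ be the dual lattice. Choose representatives $\nu_1,\dots,\nu_s$ of the nonzero cosets of $\Lambda/\Lambda_{\rm tors}$ in $\Lambda^\vee$. Each $\mathbf P^{\nu_i}$ has empty generic fiber, so after shrinking $B$ it is empty. Suppose that a nonzero multiple of $\xi\in\NS(S_b)$ lies in $\Lambda$. The numerical class of $\xi$ then lies in $\Lambda^\vee$, and after subtracting an element of $\Lambda$ it is $0$ or some $\nu_i$. The second case has been excluded. So $\xi$ is torsion, and it lies in $\Lambda$.
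\end{proof}

\begin{thm}[Andr\'e \cite{And}, Ambrosi \cite{Amb}, Christensen \cite{Chr}]\label{thm:aac}
If $k\neq\Fbar$, there is a point $b\in B(k)$ with $\rho(S_b)=\rho(\cS_{\overline\eta})$.
\end{thm}

Applying this to open subsets of $B$ shows that such points are dense. Over $\Fbar$ we use the following substitute. Its proof is the comparison argument of Ambrosi \cite{Amb}.

\begin{lem}\label{lem:crys}
Suppose that $f$ is defined over a finite field and $B$ is smooth. Let $b$ be a closed point, and consider the quotient of $H^2(S_{\overline b})(1)$ by its geometric monodromy invariants. If no eigenvalue of Frobenius at $b$ on this quotient is a root of unity, then $\rho(S_{\overline b})=\rho(\cS_{\overline\eta})$.
\end{lem}

\begin{proof}
Enlarge the finite field so that $b$ and generators of $\NS(S_{\overline b})$ are defined over it. By \cite{Amb}, the second crystalline cohomology groups of the fibers form an overconvergent $F$-isocrystal $\mathcal M$ on $B$. It has the same Frobenius polynomials at closed points as $R^2f_*\Ql$ \cite{KM}. So the duals of these two pure objects have the same $L$-function.

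In both theories, the factor of highest weight in this $L$-function is given by the top cohomology with compact support \cite{WeilII,Ked}. Up to a twist, that group is dual to the space of geometric global sections. Hence Frobenius has the same eigenvalues on $H^0(B,\mathcal M)$ as on the $\ell$-adic invariants. The hypothesis now forces the crystalline class of every divisor on $S_b$ to lie in $H^0(B,\mathcal M)$. By Morrow's variational Tate theorem \cite[Theorem 1.4]{Mor}, a divisor class that extends to a flat global section is the restriction of the class of a $\mathbb Q$-divisor on $\cS$.
\end{proof}

\subsection{The Radon transform}\label{sec:radon}

Let $\cI$ be the intersection complex of $X$, placed so that $\cI|_{X^{\reg}}=\Ql$. Thus $\cI[3]$ is a simple perverse sheaf and $\IH^i(X)=H^i(X,\cI)$. If $S$ is any effective ample Cartier divisor, Artin vanishing on $X\setminus S$ shows that
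\begin{equation}\label{eq:wl}
\IH^i(X)\to H^i(S,\cI)\quad\text{is bijective for $i\leq1$ and injective for $i=2$.}
\end{equation}

The \emph{Radon transform} of a complex on $\PP^N$ is obtained by pulling back to the universal hyperplane, shifting by $N-1$, and pushing forward to $P$.

\begin{thm}[{Brylinski \cite[\S5]{Bry}; see \cite[Chapter IV]{KW}, \cite[1.6.1]{Bei}}]\label{thm:radon}
Let $\mathcal R$ be the Radon transform of a simple perverse sheaf. Then ${}^p\mathcal H^i(\mathcal R)$ is constant for $i\neq0$, and ${}^p\mathcal H^0(\mathcal R)$ has at most one nonconstant Jordan--H\"older factor.
\end{thm}

Put $\mathcal F^i=R^i\pi_*\mathrm{pr}^*\cI$. Its stalk at a member $Y$ is $H^i(Y,\cI)$. Since $\mathrm{pr}$ is smooth, its geometric generic stalk is $\IH^i(\Yg)$.

\begin{prop}\label{prop:radon}\leavevmode
\begin{enumerate}
\item There is an orthogonal decomposition $\IH^2(\Yg)=\IH^2(X)\oplus V$, where $V$ is zero or a nontrivial irreducible representation of $\Gal(\overline K/K)$.
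\item For every member $Y$, the specialization map $H^2(Y,\cI)\to\IH^2(\Yg)$ is injective.
\item For $i\neq2$, the sheaf $\mathcal F^i$ is constant on a dense open subset of $P$.
\end{enumerate}
\end{prop}

\begin{proof}
The Radon transform of $\cI[3]$ is $\mathcal R=R\pi_*\mathrm{pr}^*\cI[N+2]$. By the decomposition theorem \cite[\S\S5.3--5.4, 6.1--6.2]{BBD}, it is a direct sum of shifted simple perverse sheaves. By Theorem~\ref{thm:radon}, all the summands are constant except possibly one, $\mathcal K$, which is perverse. This gives (3).

The sheaf $\mathcal F^2=\mathcal H^{-N}(\mathcal R)$ is the sum of a constant sheaf and $\mathcal H^{-N}(\mathcal K)$. The latter is zero unless $\mathcal K$ has support $P$. In that case it is $j_*\mathcal V$, for a nontrivial irreducible local system $\mathcal V$ on an open subset $j\colon P^\circ\hookrightarrow P$. This gives (2).

It also shows that the invariants in $\IH^2(\Yg)$ come from $H^{-N}(P,\mathcal R)=\IH^2(\mathcal Y)$. This group is spanned by $\IH^2(X)$ and the hyperplane class of $P$, and the latter vanishes on fibers. By \eqref{eq:wl}, the invariants are $\IH^2(X)$. They are orthogonal to $V=\mathcal V_{\overline\eta}$, since $V$ has no invariant linear form.
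\end{proof}

So $r=\dim V$. We define $G\subset O(V)$ to be the Zariski closure of the image of $\Gal(\overline K/K)$. It is unchanged by extension of the algebraically closed field $k$.

\subsection{Sectional genus}\label{sec:genus}

The next lemma is classical over $\mathbb C$. We give a proof that does not use Kodaira vanishing.

\begin{lem}\label{lem:surface}
Let $S\subset\PP^n$ be a normal surface, and let $g$ be the genus of a general hyperplane section $C$. Then $g\geq q(S)$. Equality holds if and only if $S$ is covered by lines or $(S,\cO_S(1))\cong(\PP^2,\cO(2))$.
\end{lem}

\begin{proof}
Let $\tilde S$ be a resolution and $q=q(S)$. We first observe:
\begin{itemize}
\item[$(*)$] if $D\subset\tilde S$ is a reduced curve with $D^2>0$, then the geometric genera of its components add up to at least $q$.
\end{itemize}
Otherwise some nonconstant map from $\tilde S$ to a quotient of $\Alb(S)$ would contract $D$, contrary to the Hodge index theorem. In particular $g\geq q$.

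Suppose that $S$ is covered by lines. The strict transform $\lambda$ of a general line in a covering family is a smooth rational curve with $\lambda^2\geq0$ and $\lambda\cdot C=1$. If $\lambda^2>0$, then $C^2=1$ by the index theorem, and $S$ is a plane. If $\lambda^2=0$, then $\lambda$ is a fiber of a ruling of $\tilde S$, and $C$ is a section. In both cases $g=q$. Equality is also clear for $(\PP^2,\cO(2))$.

Conversely, assume that $g=q$ and that $S$ is not covered by lines. Suppose $S$ has a singular point $o$. Projection from $o$ is generically finite, as $S$ is not a cone. So a general hyperplane section $D$ through $o$ is irreducible, and its strict transform has positive self-intersection. It is reduced, because a general hyperplane through $o$ and a smooth point $x$ is transverse to $S$ at $x$. But $D$ has arithmetic genus $g$ and is singular at $o$, which contradicts $(*)$. Hence $S$ is smooth.

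The bundle of $1$-jets of $\cO_S(1)$ has rank $3$ and second Chern number
\[c_2(S)+4g-4+\deg S=b_2(S)-2+\deg S>0.\]
So every pencil of hyperplane sections has a singular member, and the dual variety is a hypersurface. The conormal variety has dimension $n-1$, so it is generically finite over the dual variety. Thus some hyperplane section $D$ has a finite nonempty singular locus. It is reduced and connected. If $D_1,\dots,D_s$ are its components, then
\[q=p_a(D)=\sum_ip_a(D_i)+\Big(\sum_{i<j}D_i\cdot D_j-s+1\Big).\]
By $(*)$, the $D_i$ are smooth and form a tree with transverse intersections. As $D$ is singular, $s\geq2$.

A leaf $D_i$ of the tree satisfies $D_i^2=\deg D_i-1$. A line of self-intersection $0$ would move in a covering family, so every leaf has $D_i^2>0$. By the index theorem any two leaves meet. Hence $s=2$, $D_1^2=D_2^2=D_1\cdot D_2=1$, and $D_1\equiv D_2$. Now $(*)$ gives $q=g(D_1)+g(D_2)\geq2q$, so $q=0$ and $D_1\cong\PP^1$. Therefore $S$ is rational, and the ample curve $D_1$ defines a finite morphism $S\to\PP^2$ of degree $1$.
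\end{proof}

We will use the classical equality $q(S)=q(X)$ for a general hyperplane section $S$ of $X$. It is also part of Theorem~\ref{thm:inj}, whose proof is independent of this subsection.

\begin{prop}\label{prop:genus}
Let $\cL_0$ be very ample and $d\geq2$, and assume that $(X,\cL_0,d)$ is not exceptional. Then general members $S\in|\cL_0|$ and $S'\in|\cL_0^{\otimes(d-1)}|$ meet in a smooth curve $C\subset X^{\reg}$ with $g(C)>q(X)$. If $d=2$, the lines on $(X,\cL_0)$ form a family of dimension at most $2$.
\end{prop}

\begin{proof}
Suppose that $g(C)=q(X)=q(S)$, and apply Lemma~\ref{lem:surface} to $S$ embedded by $\cL_0^{\otimes(d-1)}$. If $d\geq3$ there are no lines in this embedding. Then $d=3$ and $\cL_0^3=1$, which is the exceptional case $X=\PP^3$. So let $d=2$, and embed $X$ by $\cL_0$.

Assume first that $q(X)=0$. Then $C\cong\PP^1$ and $S$ is rational, so $H^1(\cO_S)=0$. Restriction to $C$ shows that $H^1(\cO_S(m-1))\to H^1(\cO_S(m))$ is surjective for $m\geq1$ and injective for $m\leq0$. Hence $H^1(\cO_S(m))=0$ for all $m$. Since $H^1(\cO_X(m))=0$ for $m\ll0$ by normality, restriction to $S$ gives $H^1(\cO_X)=0$. Therefore $h^0(\cO_X(1))=h^0(\cO_C(1))+2=\deg X+3$, and $X$ has minimal degree. By the theorem of del Pezzo and Bertini, valid in every characteristic \cite[Theorem 1]{EH}, $X$ is $\PP^3$, a quadric, a possibly singular rational normal scroll, or the Veronese cone. All of these are exceptional.

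Assume next that $q(X)>0$. Then $S$ is covered by lines, and the Albanese map $a$ of $X$ is constant along them. So a general hyperplane through a general point $x$ meets the fiber of $a$ through $x$ in a set whose closure contains a line. It follows that the fibers of $a$ are surfaces.

Let $\Gamma$ be the smooth projective curve whose function field is the algebraic closure of $k(a(X))$ in $k(X)$. The generic fiber of $X\dashrightarrow\Gamma$ is geometrically integral \cite[Lemma 7.2]{Bad}. A general hyperplane section of the closure of a general fiber is irreducible and reduced, and it contains a line. So the fibers are planes. They define a morphism from $\Gamma$ to a Grassmannian, and the pullback of the universal plane exhibits $X$ as a scroll. This contradiction proves the first assertion.

A $3$-dimensional family of lines cannot lie on a surface. If $X$ had one, the lines through any point $x$ would sweep out a cone of dimension at least $2$, and every hyperplane through $x$ would contain one of them. Then $S$ would be covered by lines, and $g(C)=q(X)$ by Lemma~\ref{lem:surface}.
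\end{proof}

\section{Injectivity}\label{sec:inj}

This section proves Theorem~\ref{thm:main}\eqref{m1} in the following form. For the geometric generic member, the source of the restriction map is $\Cl(X_{\overline K})$.

\begin{thm}\label{thm:inj}
Under Assumption~\ref{ass}, let $Y$ be either $\Yg$ or a general member of $|\cL|$. Then restriction to $Y$ is bijective on $\Cl^0$ and injective on $\Cl$, and its cokernel is finitely generated and free.
\end{thm}

In \S\ref{sec:net} we treat the generic member of a net. In \S\ref{sec:general} we deduce the theorem.

\subsection{A fibration by curves}\label{sec:net}

Let $\Omega$ be an algebraically closed field and $a,b,x$ indeterminates. Put
\[y=ax+b,\qquad\Omega'=\overline{\Omega(a,b)},\qquad F=\Omega(x,y),\qquad F'=\Omega'(x).\]
Thus $F$ is the function field of $\PP^2_\Omega$, and $F'$ is that of its geometric generic line $m\subset\PP^2_{\Omega'}$.

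\begin{lem}\label{lem:fields}
The field $F$ is algebraically closed in $F'$.
\end{lem}

\begin{proof}
Let $F_1\subset F'$ be a finite separable extension of $F$. It defines a connected \'etale cover of an open subset of $\PP^2$. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou}, the preimage of $m$ is irreducible, so $F_1\otimes_FF'$ is a field. It has $F'$ as a quotient, so $F_1=F$.

It remains to consider an element $h\in F$ that is a $p$th power in $F'$, where $p=\chara\Omega>0$. Differentiating along $m$ gives $h_x+ah_y=0$. Since $a$ is transcendental over $F$, both partial derivatives vanish, and $h\in F^p$.
\end{proof}

Now choose $\Omega\supset k$ and three members of $|\cL_\Omega|$ whose coefficients are algebraically independent over $k$. They meet transversally in finitely many smooth points. Blowing these up gives a morphism $\phi\colon X'\to\PP^2_\Omega$ with $1$-dimensional fibers. Each exceptional divisor is a section. So the generic fiber $C$ is a smooth geometrically connected curve with an $F$-point.

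The surface $Y'=\phi^{-1}(m)$ is the blowup at the same points of a member $Y$ of the net. This $Y$ is the base change of $\Yg$ along an embedding $\overline K\subset\Omega'$. The natural map $\iota\colon Y'\to X'$ is flat, and it is invariant under $\Sigma=\Gal(\Omega'/\Omega(a,b))$.

\begin{prop}\label{prop:net}
The map $\iota^*\colon\Cl(X')\to\Cl(Y')$ is injective with torsion-free cokernel.
\end{prop}

\begin{proof}
We first describe the vertical divisors, that is, those missing the generic fiber. The fibers of $Y'\to m$ form a generic pencil of hyperplane sections of $\Yg\subset\PP^{N-1}$. The conormal variety of $\Yg$ has dimension at most $N-2$. So the hyperplanes tangent to it along a curve have codimension at least $2$, and every fiber of $Y'\to m$ is a reduced divisor.

Let $Z$ be a vertical prime divisor on $X'$. Its image is a curve $R$, which $m$ meets transversally. Hence $\iota^*\phi^*R$ is reduced, and so are $\phi^*R$ and $\iota^*Z$. The divisor $\iota^*Z$ has a component in each fiber over $m\cap R$. Its components form a single $\Sigma$-orbit, because the pairs $(z,\text{line through }\phi(z))$ with $z\in Z$ form an irreducible variety.

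Every component of a reducible fiber of $Y'\to m$ occurs in some $\iota^*Z$. Indeed, the point of $m$ below such a fiber lies neither over the generic point of $\PP^2_\Omega$ nor over a closed point.

Let $W$ be the group of vertical divisors on $Y'$ modulo sums of whole fibers. Since the fibers are reduced, $W$ is torsion-free, and each element has a unique effective representative containing no whole fiber. If the element is $\Sigma$-invariant, so is this representative, which is then $\iota^*$ of a vertical divisor. A whole fiber has class $\iota^*\phi^*\cO(1)$. We conclude:
\begin{itemize}
\item[$(**)$] a vertical divisor whose image in $W$ is $\Sigma$-invariant has its class in $\iota^*\Cl(X')$.
\end{itemize}
Note also that a principal vertical divisor on $Y'$ is the divisor of an element of $F'$.

Suppose $\iota^*E\sim0$. Then $E|_C$ is trivial over $F'$, hence over $F$, so we may take $E$ vertical. Now $\iota^*E$ is a combination of whole fibers of total degree $0$. By the description of the divisors $\iota^*Z$, the divisor $E$ is the pullback of a divisor of degree $0$ on $\PP^2$. So $E\sim0$.

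Suppose $nD\sim\iota^*E$ with $n\geq1$. Then $D$ defines an $F'$-point of $\mathbf{Pic}_{C/F}$ whose $n$th multiple is an $F$-point. Multiplication by $n$ has finite fibers, so this point is algebraic over $F$. By Lemma~\ref{lem:fields} it is an $F$-point. Since $C(F)\neq\emptyset$, it is the class of $E_1|_C$ for a divisor $E_1$ on $X'$.

Replace $D$ by $D-\iota^*E_1$ and $E$ by $E-nE_1$. We may then take both to be vertical, and $nD=\iota^*E$ in $W$. So $nD$ is $\Sigma$-invariant in $W$. Since $W$ is torsion-free, $D$ is invariant too, and $(**)$ applies.
\end{proof}

\subsection{Generic and general members}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
The exceptional divisors generate matching direct summands of $\Cl(X')$ and $\Cl(Y')$. So $\Cl(X_\Omega)\to\Cl(Y)$ is injective with torsion-free cokernel. For every $n\geq1$ it is therefore bijective on $n$-torsion and injective modulo $n$.

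It follows that the homomorphism $\mathbf{Cl}^0(X)_{\Omega'}\to\mathbf{Cl}^0(Y)$ is injective on torsion points and bijective on $\ell$-adic Tate modules. Hence it is bijective on points. Since $\Cl^0$ is divisible, $\Cl/n=\Clns/n$, and $\Cl[n]\to\Clns[n]$ is onto. So $\Clns(X)\to\Clns(Y)$ is injective modulo $n$ and surjective on $n$-torsion, for all $n$. Such a map of finitely generated groups is injective with torsion-free cokernel. These statements descend from $\Omega'$ to $\overline K$, which proves the theorem for $\Yg$.

Spread out a resolution of $\Yg$ to a smooth projective family
\begin{equation}\label{eq:family}
\cS\longrightarrow B,
\end{equation}
where $B$ is smooth, and finite over a dense open subset of $P$. We may assume that each $S_b$ is a resolution of the corresponding member $Y_b$, that its exceptional curves are the specializations of the generic ones, and that Lemma~\ref{lem:sp} applies. Dividing by the exceptional curves, we find that both maps in
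\begin{equation}\label{eq:chain}
\Clns(X)\longrightarrow\Clns(\Yg)\longrightarrow\Clns(Y_b)
\end{equation}
are injective with torsion-free cokernel. So the same holds for their composite.

After shrinking $B$, the Albanese map of $X$ gives a morphism $\cS\to\Alb(X)$, and hence a homomorphism $\mathbf{Cl}^0(X)\times B\to\mathbf{Pic}^\tau_{\cS/B}$. Over the geometric generic point it is injective on points, and its source and target have the same dimension. Both properties hold over a dense open subset of $B$, and there $\Cl^0(X)\to\Cl^0(Y_b)$ is bijective.
\end{proof}

From now on we write $Q=\Clns(\Yg)/\Clns(X)$. It is a free abelian group, unchanged by extension of the algebraically closed field $k$.

\begin{cor}\label{cor:vg}
For general $Y=Y_b$, the cokernel of $\Cl(X)\to\Cl(Y)$ contains $Q$, with equality if and only if $\rho(S_b)=\rho(\cS_{\overline\eta})$. If $k\neq\Fbar$, equality holds for very general $Y$.
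\end{cor}

\begin{proof}
The first assertion follows from \eqref{eq:chain}. It shows that the condition on $b$ depends only on the image of $b$ in $P$. Now apply Theorem~\ref{thm:aac}.
\end{proof}

\section{Surjectivity}\label{sec:surj}

It remains to compute $Q$.

\begin{thm}[Lemma~\ref{lem:dichotomy} and Propositions~\ref{prop:infinite}, \ref{prop:exceptional} and~\ref{prop:finite}]\label{thm:surj}
Under Assumption~\ref{ass}:
\begin{enumerate}
\item $Q=0$ if $G$ is infinite, and $Q\cong\mathbb Z^r$ if $G$ is finite.
\item Let $\cL=\cL_0^{\otimes d}$ with $\cL_0$ very ample and $d\geq2$. If $(X,\cL_0,d)$ is exceptional, then $Q\neq0$. Otherwise $G$ is infinite.
\end{enumerate}
\end{thm}

With Corollary~\ref{cor:vg}, this gives parts \eqref{m2} and \eqref{m4} of Theorem~\ref{thm:main}, and Theorem~\ref{thm:d=1}. We treat infinite monodromy in \S\ref{sec:infinite}, the exceptional triples in \S\ref{sec:exceptional}, and finite monodromy in \S\ref{sec:finite}. Corollary~\ref{cor:adjoint} is proved in \S\ref{sec:adjoint}, and Theorem~\ref{thm:main}\eqref{m3} in \S\ref{sec:Fp}.

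\subsection{Infinite monodromy}\label{sec:infinite}

\begin{lem}\label{lem:dichotomy}
The space $Q\otimes\Ql$ is isomorphic to the intersection of $V(1)$ with the span of the divisor classes. If $Q\neq0$, then $Q$ has rank $r$ and $G$ is finite.
\end{lem}

\begin{proof}
The group $\Gal(\overline K/K)$ acts on $\Clns(\Yg)$ through a finite quotient. Taking norms shows that an invariant class has a nonzero multiple represented by a divisor defined over $K$. That divisor extends to $\mathcal Y$, and $\Cl(\mathcal Y)=\Cl(X)\oplus\mathbb Z\,\pi^*\cO(1)$. So the invariants of $\Clns(\Yg)_{\mathbb Q}$ are $\Clns(X)_{\mathbb Q}$.

Hence $Q\otimes\Ql$ is the sum of the nontrivial isotypic components of $\Clns(\Yg)\otimes\Ql$. By Proposition~\ref{prop:radon}, this sum is the intersection with $V(1)$, and it is either $0$ or all of $V(1)$. In the second case the action on $V$ factors through a finite group.
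\end{proof}

\begin{prop}\label{prop:infinite}
Suppose that some member of $|\cL|$ is a sum $S_1+S_2$ of effective ample Cartier divisors meeting in a smooth connected curve $C\subset X^{\reg}$ with $g(C)>q(X)$. Then $G$ is infinite. In particular, $G$ is infinite if $\cL=\cL_0^{\otimes d}$, $d\geq2$, and $(X,\cL_0,d)$ is not exceptional.
\end{prop}

\begin{proof}
We may assume that $k$ is the algebraic closure of a finitely generated field $k_0$ over which all the data are defined. Consider the Mayer--Vietoris sequence
\[H^1(S_1,\cI)\oplus H^1(S_2,\cI)\longrightarrow H^1(C)\longrightarrow H^2(S_1\cup S_2,\cI).\]
By \eqref{eq:wl}, the first map has the same image as $\IH^1(X)\to H^1(C)$. This factors through $H^1(X^{\reg})$, so the image has dimension at most $2q(X)$. Hence the cokernel $A$ of the first map is nonzero. It is a representation of $\Gal(k/k_0)$, pure of weight $1$.

By Proposition~\ref{prop:radon}(2), $A$ injects into $H=\IH^2(\Yg)$. Let $\Pi=\Gal(\overline K/k_0(P))$. The injection is equivariant for a decomposition group $\Delta\subset\Pi$ of the $k_0$-point $[S_1+S_2]$, and $\Delta$ maps onto $\Gal(k/k_0)$.

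Suppose that $G$ is finite. Choose an open subgroup $\Pi_1\subset\Pi$ whose image in $\mathrm{GL}(H)$ meets $G$ trivially. Then $\Pi_1$ acts on $H$ through its image in $\Gal(k/k_0)$. After shrinking $\Pi_1$, the subgroup $\Delta\cap\Pi_1$ has the same image. So $A\hookrightarrow H$ is $\Pi_1$-equivariant. But $\Pi_1$ is the absolute Galois group of a finitely generated field, and $H$ is pure of weight $2$, being contained in $H^2$ of a resolution of $\Yg$. This is a contradiction.

The last assertion follows from Proposition~\ref{prop:genus}.
\end{proof}

\subsection{The exceptional triples}\label{sec:exceptional}

\begin{prop}\label{prop:exceptional}
Let $(X,\cL_0,d)$ be exceptional and $\cL=\cL_0^{\otimes d}$. The rank of $Q$ is $6$ for cubics in $\PP^3$, $5$ for the smooth quadric, and $7$ for the Veronese cone. For a scroll of degree $\delta=\cL_0^3$ it is $2\delta-1$ if the planes of the scroll contain a common line, and $2\delta$ otherwise.
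\end{prop}

\begin{proof}
Write $Y=\Yg$. In the first three cases $\Cl(X)=\mathbb Z$, and $Y$ is a smooth del Pezzo surface of degree $3$, $4$ and $2$ respectively. (The Veronese cone is $\PP(1,1,1,2)$, and $Y$ has weighted degree $4$.) So $\rho(Y)$ is $7$, $6$ and $8$.

Let $\mu\colon\PP(\mathcal E)\to X$ be a scroll over a curve $\Gamma$, and let $Y'=\mu^{-1}(Y)$. On each plane, $|\cL|$ cuts out all conics. Nonreduced conics have codimension $3$. Conics that are singular at a point of a given proper closed subset of the plane have codimension at least $2$. Hence $Y'\to\Gamma$ is a generically smooth family of reduced conics. The singular points of its fibers lie where $\mu$ is an isomorphism onto an open subset of $X^{\reg}$. Since $Y$ is smooth there, $Y'$ is smooth.

Let $h$ be the class of $\cO(1)$ and $\sigma$ the class of a plane, so that $h^3=\delta$ and $h^2\sigma=1$. Adjunction gives $K_{Y'}\equiv-h+(\delta+2g(\Gamma)-2)\sigma$. So $K_{Y'}^2=8(1-g(\Gamma))-2\delta$, and $\rho(Y')=2\delta+2$.

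Since $\mu$ embeds each plane, the image of an exceptional prime divisor of $\mu$ is a curve lying in all the planes. So it is a common line. If there is no common line, then $Y'=Y$ and $\Clns(X)$ has rank $2$. If there is a common line $\lambda$, the only exceptional divisor is $\lambda\times\Gamma$, and $\Clns(X)$ has rank $1$. In that case $Y'\to Y$ contracts exactly the two curves over $Y\cap\lambda$, so $\Clns(Y)$ has rank $2\delta$.
\end{proof}

\subsection{Finite monodromy}\label{sec:finite}

We use the Tate conjecture for homomorphisms of abelian varieties over finitely generated fields. It is a theorem of Tate, Zarhin, Mori and Faltings; see \cite{Tate}, \cite[Chapitre XII]{MB} and \cite[Chapter VI]{FW}. Applied to Jacobians, it says that a Galois-invariant class in $H^2(C_1\times C_2)(1)$, for smooth projective curves $C_i$ over such a field, is a linear combination of divisor classes.

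\begin{prop}\label{prop:finite}
If $G$ is finite, then $V(1)$ lies in the span of the divisor classes of $\Yg$. Consequently $Q\cong\mathbb Z^r$.
\end{prop}

\begin{proof}
We may assume that $V\neq0$ and that $k$ is the algebraic closure of a finitely generated field of definition $k_0$. We enlarge $k_0$ by finite extensions when needed. A cohomology class on a $k$-variety is \emph{Tate} if it is fixed by an open subgroup of $\Gal(k/k_0)$.

\smallskip
\noindent\textbf{Step 1: Tate classes on a total space.}
An open subgroup of $\Gal(\overline K/k_0(P))$ centralizes the finite group $G$. By Schur's lemma it acts on $V(1)$ by scalars. These preserve the intersection form, so they are $\pm1$. Thus $\Gal(\overline K/k_0(P))$ acts on $V(1)$ through a finite group.

Let $P^\circ\subset P$ be a small affine open subset, and let $B\to P^\circ$ be the connected \'etale $G$-cover that trivializes $V$. Put
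\[\mathcal U=\{(x,b)\in X^{\reg}\times B: x\in Y_b\}.\]
Fix $b_0\in B(\overline K)$ above $\overline\eta$. The fiber of $\mathcal U$ over $b_0$ is $\Yg^{\reg}$. We claim that each $\alpha\in V(1)\subset H^2(\Yg^{\reg})(1)$ is the restriction of a Tate class $\tilde\alpha\in H^2(\mathcal U)(1)$.

Resolve the generic member over the perfect closure of $k(B)$, and spread out. After shrinking $P^\circ$, this gives a finite purely inseparable cover $B'\to B$ and a smooth projective family $f\colon\cS'\to B'$ containing $\mathcal U\times_BB'$ as an open subset. The class $\alpha$ gives a Tate class in $H^0(B',R^2f_*\Ql)(1)$. By hard Lefschetz and Deligne's criterion \cite{Del68}, there is a splitting $Rf_*\Ql\cong\bigoplus R^if_*\Ql[-i]$ over $k_0$. So $\alpha$ lifts to a Tate class on $\cS'$. We restrict it to $\mathcal U\times_BB'$, which has the same \'etale cohomology as $\mathcal U$. This proves the claim.

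\smallskip
\noindent\textbf{Step 2: A family of products of curves.}
Let $T$ be a small open subset of the Grassmannian of lines in $P$. For $m\in T$, let $C_m\subset X^{\reg}$ be the base curve of the pencil $m$, and let $B_m\subset B$ be the preimage of $m$. Both curves are smooth and connected, by Bertini's theorems; $C_m$ is projective and $B_m$ is affine. They form families $c\colon\mathcal C\to T$ and $e\colon\mathcal B\to T$. Every member of a pencil contains its base curve, so there is a morphism
\[Z=\mathcal C\times_T\mathcal B\longrightarrow\mathcal U,\qquad(m,x,b)\longmapsto(x,b).\]
It is $G$-equivariant, where $G$ acts trivially on $\mathcal C$. Let $\zeta\in H^2(Z)(1)$ be the pullback of $\tilde\alpha$.

Let $m$ be the geometric generic point of $T$. The restriction of $\zeta$ to
\[H^2(C_m\times B_m)(1)=H^2(C_m)(1)\oplus\big(H^1(C_m)\otimes H^1(B_m)\big)(1)\]
is fixed by the absolute Galois group of $k_0(T)$. Let $\overline B_m$ be the smooth compactification of $B_m$. Since $H^1(B_m)/H^1(\overline B_m)$ has weight $2$, the second component lies in $(H^1(C_m)\otimes H^1(\overline B_m))(1)$. By the theorem recalled above, the restriction of $\zeta$ is a combination of divisor classes. Taking norms, we may assume that the divisors are defined over $k(T)$, and then they extend to $Z$. So there is a combination $\theta$ of divisor classes on $Z$ such that $\zeta-\theta$ vanishes on $C_m\times B_m$.

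Shrink $T$ so that $Re_*\Ql$ is lisse and commutes with base change, and so that $c$ and $e$ have finite \'etale multisections. These split off the constant sheaf:
\[Rc_*\Ql=\Ql\oplus\mathcal M,\qquad Re_*\Ql=\Ql\oplus\mathcal N,\]
with $\mathcal M$ and $\mathcal N$ in degrees $\geq1$. The K\"unneth formula gives
\[H^2(Z)=H^2(T)\oplus H^2(T,\mathcal M)\oplus H^2(T,\mathcal N)\oplus H^0(T,R^1c_*\Ql\otimes R^1e_*\Ql).\]
Restriction to the geometric generic fiber respects this decomposition and is injective on the last summand. Hence
\[\zeta=\theta+\zeta_{\mathcal C}+\zeta_{\mathcal B},\]
where $\zeta_{\mathcal C}$ is pulled back from $\mathcal C$ and $\zeta_{\mathcal B}$ from $\mathcal B$. Any $\gamma\in G$ fixes $\zeta_{\mathcal C}$. Therefore $\gamma^*\zeta-\zeta$ is the sum of a combination of divisor classes and a class pulled back from $\mathcal B$.

\smallskip
\noindent\textbf{Step 3: Restriction to a pencil on $\Yg$.}
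A general pencil of hyperplane sections of $\Yg$ corresponds to a one-parameter family of lines in $P_{\overline K}$ through $\overline\eta$. As $\overline\eta$ is generic, an affine open subset $T'$ of this family lies in $T_{\overline K}$. Map $T'$ to $\mathcal B$ by $m\mapsto(m,b_0)$. Then $Z\times_{\mathcal B}T'=\mathcal C\times_TT'$, and its map to $\mathcal U$ is birational onto the fiber $\Yg^{\reg}$.

Since $T'$ is an affine curve over $\overline K$, we have $H^2(T')=0$. So classes from $\mathcal B$ vanish on $Z\times_{\mathcal B}T'$. Divisor classes vanish on a dense open subset of it. Thus $\gamma^*\alpha-\alpha$ vanishes on a dense open subset of $\Yg$. By the Gysin sequence on a resolution, it is a combination of classes of curves.

The elements $\gamma^*\alpha-\alpha$ span $V(1)$, because $V$ is irreducible and nontrivial. The last assertion follows from Lemma~\ref{lem:dichotomy}.
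\end{proof}

\subsection{Characteristic zero and large characteristic}\label{sec:adjoint}

\begin{proof}[Proof of Corollary~\ref{cor:adjoint}]
The space $H^0(\omega_{\tilde X}\otimes\mu^*\cL)$ does not depend on the resolution. By Theorem~\ref{thm:d=1}, we must show that it vanishes if and only if $G$ is finite. We take $\ell=2$ and $p_0\geq2$.

In characteristic $0$ we may assume $k=\mathbb C$. For very general $Y$, the surface $\tilde Y=\mu^{-1}(Y)$ is smooth. By the theorem of the fixed part \cite[4.1.1]{HodgeII}, the invariant part of $H^2(\tilde Y,\mathbb Q)$ is the image of $H^2(\tilde X,\mathbb Q)$. So $V$ corresponds to the Hodge structure orthogonal to this image and to the exceptional curves.

By Lemma~\ref{lem:dichotomy} and Proposition~\ref{prop:finite}, $G$ is finite if and only if $V$ is algebraic. By the Lefschetz $(1,1)$ theorem, this means that $H^2(\cO_{\tilde X})\to H^2(\cO_{\tilde Y})$ is onto. By the long exact sequence and Serre duality, this is equivalent to surjectivity of $H^0(\omega_{\tilde X})\to H^0(\omega_{\tilde X}(\tilde Y))$. That says that all sections of $\omega_{\tilde X}\otimes\mu^*\cL$ vanish on the general $\tilde Y$, that is, that they are all zero.

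Over all algebraically closed fields, the pairs $(X,\cL)$ with $\cL^3\leq\delta$ have $N\leq\delta+2$ and form a bounded family \cite[Corollary 6.11]{SGA6}. They are therefore the geometric fibers of finitely many flat families over integral schemes $M$ of finite type over $\mathbb Z$. If $M$ does not dominate $\Spec\mathbb Z$, we take $p_0$ at least its characteristic. By noetherian induction, it suffices to treat a dense open subset of an $M$ that dominates $\Spec\mathbb Z$.

Spread out a resolution of the generic fiber. After shrinking $M$, the number $h^0(\omega_{\tilde X}\otimes\mu^*\cL)$ is constant, and the resolutions $\tilde Y=\mu^{-1}(Y)$ form a smooth projective family over an open subset of $P\times M$ that meets every fiber. The group $G$ is finite exactly when the monodromy group of $H^2(\tilde Y)$ is finite. Pink's specialization theorem \cite[Theorem 8.18.2]{ESDE} says that, for a lisse sheaf on a smooth family with geometrically connected fibers, the geometric monodromy group of the fibers is constant over a dense open subset of the base. So the equivalence spreads from the generic point of $M$ to an open subset.
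\end{proof}

\begin{rem}\label{rem:fermat}
In characteristic $p$, let $X\subset\PP^4$ be the Fermat hypersurface of degree $p^e+1$. Each smooth hyperplane section is projectively equivalent to the Fermat surface \cite{Bea}, so it contains a line. The class of that line does not come from $\Cl(X)=\mathbb Z\,\cO(1)$. On the other hand, $\omega_X=\cO(p^e-4)$ is very ample for $p^e\geq5$.
\end{rem}

\subsection{Surjectivity over $\Fbar$}\label{sec:Fp}

\begin{thm}\label{thm:Fp}
Let $k=\Fbar$ and $\cL=\cL_0^{\otimes d}$, where $\cL_0$ is very ample, $d\geq2$, and $(X,\cL_0,d)$ is not exceptional. Then $G\supset SO(V)$. If $r$ is even, then $\Cl(X)\to\Cl(Y)$ is an isomorphism for a Zariski dense set of $Y\in|\cL|$.
\end{thm}

We use Katz's method of moments, together with Larsen's alternative \cite[Theorem 1.1.6]{Katz}. The latter says that if $\dim V\geq2$, a reductive subgroup $G\subset O(V)$ with $\dim(V^{\otimes4})^G=3$ is finite or contains $SO(V)$.

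\begin{proof}
The group $G$ is reductive because $V$ is irreducible. It is infinite by Proposition~\ref{prop:infinite}, so $r\geq2$. Put $M_4=\dim(V^{\otimes4})^G$. We have $M_4\geq3$, and for the first assertion we must show $M_4\leq3$.

Fix a finite field of definition, and let $\mathbb F$ be an extension of it with $t$ elements. Choose $s\in H^0(X_{\mathbb F},\cL)$ uniformly at random. For $x\in X(\mathbb F)$, let $\epsilon_x$ be $1-1/t$ if $s(x)=0$ and $-1/t$ otherwise. Put $\Theta=t^{-1}\sum_x\epsilon_x$.

Any three distinct points impose independent conditions on $s$. So do any four, unless $d=2$ and they are collinear. In that case the product of the four $\epsilon_x$ has mean $t^{-3}-t^{-4}$. There are $O(t^6)$ collinear quadruples of distinct points. Indeed, a line not contained in $X$ meets it in boundedly many points, and $X$ contains $O(t^2)$ rational lines by Proposition~\ref{prop:genus}. Since $\#X(\mathbb F)\sim t^3$, expanding the powers of $\Theta$ gives
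\begin{equation}\label{eq:moments}
\mathbb E(\Theta^2)\to1,\qquad\mathbb E(\Theta^4)\to3\qquad(t\to\infty).
\end{equation}

Identify $\Ql$ with $\mathbb C$, and let $P^\circ\subset P$ be a small open subset. For $u\in P^\circ(\mathbb F)$, let $\chi(u)$ be the trace of Frobenius at $u$ on $V(1)$. It is real and bounded, because $V(1)$ is self-dual and pure of weight $0$. The surface $Y_u$ has boundedly many singular points. At these points $\cI$ has cohomology only in degrees $0$ and $1$, of weights at most $1$. So the trace formula for $\cI|_{Y_u}$ and Proposition~\ref{prop:radon} give
\[\Theta(s)=\chi(u)+c_t+O(t^{-1/2})\qquad\text{for }u=[s]\in P^\circ(\mathbb F),\]
with a real number $c_t$ independent of $u$.

By \cite{WeilII}, the average of $\chi^j$ over $P^\circ(\mathbb F)$ is the trace of Frobenius on $(V(1)^{\otimes j})^G$, up to $O(t^{-1/2})$. The eigenvalues on these spaces have absolute value $1$. Let $t\to\infty$ along a sequence on which they all tend to $1$ for $j=2,4$. Then the averages of $\chi$, $\chi^2$ and $\chi^4$ tend to $0$, $1$ and $M_4$.

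The probability that $[s]\in P^\circ$ tends to $1$, and even powers of $\Theta$ are nonnegative. So the first limit in \eqref{eq:moments} shows that $c_t$ is bounded, and then that $1+c_t^2\leq1+o(1)$. Thus $c_t\to0$, and the second limit gives $M_4\leq3$. Hence $G\supset SO(V)$.

Now let $r$ be even. The representation $V(1)$ is defined over $\mathbb Q_\ell$, and only finitely many roots of unity have degree at most $r$ over $\mathbb Q_\ell$. The elements of $SO(V)$ having none of them as an eigenvalue form a nonempty Zariski open subset of $G$. So the elements of the arithmetic fundamental group of $P^\circ$ with no root of unity as an eigenvalue on $V(1)$ form a nonempty open set, stable under conjugation.

By Chebotarev's theorem, applied to every dense open subset of $P^\circ$, this set contains the Frobenius elements of a Zariski dense set of closed points $u$. In the family \eqref{eq:family}, $H^2(S_b)$ is the sum of $V$ and a geometrically constant part. So Lemma~\ref{lem:crys} applies at any point $b$ above such a $u$. By Corollary~\ref{cor:vg} the cokernel for $Y_u$ is $Q$, which is zero.
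\end{proof}

\begin{rem}\label{rem:parity}
If $r$ is odd, every element of $O(V)$ has an eigenvalue $\pm1$. So for general $Y$ over $\Fbar$, the space $V(1)$ contains a nonzero Tate class. The Tate conjecture for a resolution of $Y$ then implies that restriction is not surjective. For $X=\PP^3$ this is the obstruction in even degree pointed out in \cite{Ji}.
\end{rem}

\end{document}
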